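# The Resolution Complexity of Dense and Non-Uniform Random $k$-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Resolution is the proof system behind DPLL and clause-learning SAT solvers, and random $k$-SAT is the standard model for studying it on average. Random formulas with $n$ variables have polynomial-size resolution refutations once they have about $n^{k-1}$ clauses. Exponential lower bounds, however, have been limited to fewer than $n^{k/2}$ clauses, where both random restrictions and the size–width relation stop working.

We close this gap. For every $k\ge3$ and $\varepsilon>0$, random $k$-SAT with at most $n^{k-1-\varepsilon}$ clauses asymptotically almost surely requires refutations of size $\exp(n^{\Omega(1)})$. More generally, for non-uniform random $k$-SAT with $m$ clauses and largest variable probability $p_1$, we prove the lower bound $\exp(\Omega(T^{1/12}/\log n))$, where $T=(m\,p_1^{k-1})^{-1/(k-2)}$. For the uniform and geometric models this locates the onset of polynomial-size refutations up to a polylogarithmic factor.

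The bound follows from a deterministic theorem. A formula is hard for resolution whenever every small set of variables contains slightly fewer clauses than variables. The total number of variables enters this theorem only through its logarithm.

## 1 Introduction

Propositional satisfiability (SAT) is hard in the worst case, yet solvers decide many large instances quickly. To understand this contrast, one needs to know which formulas defeat the methods that solvers use.

On unsatisfiable formulas this is a question about proofs. A run of a DPLL or clause-learning solver yields a resolution refutation whose size is polynomial in the running time [7]. A lower bound on resolution size therefore applies to all branching heuristics, learning schemes and restart policies at once.

### 1.1 Uniform Random k-SAT and the size of refutations

Uniform random $k$-SAT draws $m$ independent clauses with $k$ literals over $n$ variables. The formula becomes unsatisfiable at a constant density $m/n$. This threshold was determined for large $k$ by Ding, Sly and Sun [17]. Recently, Carenini [14] proved that it exists for all $k\ge3$, and Achlioptas and Vorobyev [1] determined its value.

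Beyond the threshold, additional clauses make refutation easier, and one asks when it becomes easy. Chvátal and Szemerédi [15] proved that resolution needs exponential size at every constant density. Beame, Karp, Pitassi and Saks [6] studied growing densities in terms of
$$T=n\cdot(n/m)^{1/(k-2)}.$$
They showed that, above a sufficiently large constant density, a DPLL procedure finds refutations of size $2^{O(T)}n^{O(1)}$ with high probability. This is polynomial for $m\ge n^{k-1}/\log^{k-2}n$. They also proved exponential lower bounds for $m\le n^{(k+2)/4-\varepsilon}$. The size–width relation of Ben-Sasson and Wigderson [11], together with the width bounds of Ben-Sasson [9], extends these to $m\le n^{k/2-\varepsilon}$.

The range between $n^{k/2}$ and $n^{k-1}$ clauses remained. For $k=3$, Ben-Sasson and Galesi [10] and Atserias [5] obtained lower bounds on space, width and tree-like size in this range. We are not aware of any earlier superpolynomial lower bound on the size of general resolution refutations there, for any $k\geq 3$.

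The obstacle is that the minimum width of a refutation is about $T$, so the size–width relation yields at best $\exp(\Omega(T^2/n))$. This is trivial for $m\ge n^{k/2}$. The loss is unavoidable for general formulas, since some formulas require width about $\sqrt n$ and still have polynomial-size refutations [13]. The same obstacle has been overcome for weak pigeonhole principles [28, 29, 16] and for pseudorandom generators [30]. Those arguments use large degrees or nearly lossless expansion, and dense random $k$-CNF formulas have neither property.

### 1.2 Non-Uniform Random SAT

In industrial instances, some variables occur much more often than others. Ansótegui, Bonet and Levy [4] modeled this by drawing variables from power-law or geometric distributions. Friedrich and Rothenberger [21] allowed arbitrary distributions and determined the satisfiability threshold for $k=2$. They named resolution lower bounds for $k\ge3$ as a further goal. Bläsius et al. [12] proved such bounds for the power-law model through the size–width relation. We work with arbitrary distributions throughout.

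### 1.3 Our Results

Let $p_1\ge\dots\ge p_n$ be the variable probabilities. Our main result is the first statement of the following theorem. The second is a simple consequence of the 2-SAT threshold from [21].

**Theorem 1.1.** *Fix $k\ge3$, an ensemble of probability distributions, and $m=m(n)\ge1$. Let $\Phi$ be a non-uniform random $k$-SAT formula with $m$ clauses, and let*
$$T=\left(m\cdot p_1^{k-1}\right)^{-1/(k-2)}.$$

1. *Asymptotically almost surely, every resolution refutation of $\Phi$ has size at least $\exp(c\cdot T^{1/12}/\ln n)$, where $c>0$ depends only on $k$.*
2. *If $p_1\in o(1)$ and $m\cdot p_1\cdots p_{k-2}\cdot\sum_{i=k}^np_i^2\in\omega(1)$, then asymptotically almost surely $\Phi$ has a resolution refutation of size $O(n)$.*

In the uniform model, $T$ is the parameter from Section 1.1, and the theorem has three consequences.

1. Resolution needs size $\exp(n^{\Omega(1)})$ for all $m\le n^{k-1-\varepsilon}$. In particular, this holds for random 3-SAT with $n^{2-\varepsilon}$ clauses.
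2. Polynomial-size refutations first appear at $m=n^{k-1}/\log^{\Theta(1)}n$. Thus clause learning and plain DPLL become efficient at the same density, up to a polylogarithmic factor.
3. Spectral algorithms refute random $k$-SAT in polynomial time for $m\ge n^{k/2}\log^{O(1)}n$ [19, 3]. For $n^{k/2+\varepsilon}\le m\le n^{k-1-\varepsilon}$, typical formulas are therefore easy to refute but exponentially hard for every resolution-based solver.

We do not claim that the exponent $1/12$ is optimal. At low densities the earlier bounds are stronger.

The lower bound uses only one property of the formula. Call a CNF formula *$(r,\delta)$-sparse* if, for every set $U$ of at most $r$ variables, at most $(1-2\delta)|U|$ clauses have all their variables in $U$.

**Theorem 1.2.** *Let $\Phi$ be an $(r,\delta)$-sparse formula over $n$ variables, where $1/\delta\ge2$ is an integer, and let $\lambda=\lceil\log_2(n+1)\rceil$. If $\ell\ge2$ is an integer with*
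$$r\ge10^{19}\cdot\lambda^3\cdot\ell^{12}\cdot\delta^{-9},$$
*then every resolution refutation of $\Phi$ has size greater than $2^\ell$.*

### 1.4 Techniques

We view a refutation as a game against an adversary, following Pudlák [27]. As in [10, 5], the adversary matches clauses to variables that satisfy them. It does so inside a closure of the current clause. Such closures are standard in proof complexity [2], and ours is defined by a submodular function in the manner of Hrushovski [22].

The classical way to eliminate wide clauses is a random restriction [8]. We also choose one, but it is far too large to be applied to the formula. The adversary treats it as a preference and departs from it when a matching requires this. Each wide clause receives a quota that limits the number of departures on its variables. The main new step is to choose the quotas so that only a few of them can be nearly exhausted at any time.

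The random choice of quotas borrows from low-diameter decompositions [24, 25]. Its analysis uses Maurey's sampling argument [26]. Lemma 4.2 is in the spirit of random sampling in matroids [23].

## 2 Preliminaries

### 2.1 Mathematical Notation

We write $[n]=\{1,\dots,n\}$ and identify variables with their indices. An event holds *asymptotically almost surely* (a.a.s.) if its probability tends to one as $n\to\infty$. Constants in Landau notation may depend on $k$.

For a binomial random variable $Z$ with $s$ trials and mean $\nu$ we use the Chernoff and Hoeffding bounds
$$\Pr[Z\le\nu/2]\le e^{-\nu/8},\qquad \Pr[Z\ge2\nu]\le e^{-\nu/3},\qquad \Pr[|Z-\nu|\ge\eta s]\le2e^{-2\eta^2s}.$$

Consider a bipartite graph between a set $\mathcal E$ of clauses and a set of variables, and let $\Gamma(X)$ be the neighborhood of $X\subseteq\mathcal E$. A *matching of $\mathcal E$* is an injective map $\mu$ that sends every clause of $\mathcal E$ to one of its neighbors. It *uses* the variables in its image $\operatorname{im}\mu$. By Hall's theorem, a matching exists if and only if $|\Gamma(X)|\ge|X|$ for all $X\subseteq\mathcal E$.

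### 2.2 Boolean Satisfiability and Resolution

A clause is a set of literals on distinct variables, and a formula is a set of clauses. We write $\operatorname{var}(\cdot)$ for the set of variables of a clause or of a set of clauses. For a formula $\Phi$ and $U\subseteq[n]$, let
$$E(U)=\{D\in\Phi:\operatorname{var}(D)\subseteq U\}.$$

A *resolution refutation* of $\Phi$ is a sequence of distinct clauses that ends with the empty clause. Each clause either belongs to $\Phi$ or has the form $C=C_0\vee C_1$ for two earlier *premises* $C_0\vee x$ and $C_1\vee\overline x$, where $x\notin\operatorname{var}(C)$. For each clause of the second kind we fix its premises and write $x_C$ for the variable $x$. The *size* of the refutation is its number of clauses.

### 2.3 Non-Uniform Model

**Definition 2.1.** An *ensemble* specifies, for each $n$, probabilities $p_1\ge\dots\ge p_n>0$ with sum one. *Non-uniform random $k$-SAT* draws $m$ independent clauses. The variables of each clause are $k$ independent samples from this distribution, conditioned on being distinct. Each variable receives an independent fair sign.

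For $k=2$, Friedrich and Rothenberger [21, Theorem 1.1] proved that the satisfiability threshold has order
$$\frac{1-\sum_{i\ge1}p_i^2}{\sum_{i\ge2}p_i^2+p_1\left(\sum_{i\ge2}p_i^2\right)^{1/2}}.$$
We need only the following consequence.

**Theorem 2.2** ([21]). *Non-uniform random 2-SAT is a.a.s. unsatisfiable if $m\cdot\sum_{i\ge2}p_i^2\in\omega(1)$.*

## 3 What we are going to show

Most of the work goes into Theorem 1.2. Given a short refutation of a sparse formula, we construct a walk that starts at the empty clause and moves in each step to a premise of the current clause. The walk never reaches a clause of $\Phi$, which is impossible in a finite refutation.

At each step the adversary maintains a matching of the clauses inside a small region of variables. Every matched variable can be set to satisfy its clause while the current clause of the walk is false. Sparsity allows such a matching to be extended as long as the current clause is narrow. The difficulty is to keep it narrow.

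### 3.1 How we are going to show it

We mark a small random fraction of the variables and choose a random assignment $\sigma$. Every wide clause of the refutation then contains many marked variables on which $\sigma$ satisfies it. To reach that clause, the walk would have to depart from $\sigma$ on all of them. We track a set $B$ of marked variables that contains all current departures, and we establish three facts.

1. Enlarging the region adds only a few variables to $B$, all of them outside the old region.
2. After each step, the matching can be rearranged so that $B$ is small and gains no new elements.
3. Wide clauses can be given quotas such that any small set $B$ that respects all quotas comes close to only a few of them.

The adversary *guards* the few clauses from the third fact by including their variables in its region. By the first fact, their quotas cannot be exceeded. Section 4 supplies the tools for the first two facts, Section 5 proves the third, and Section 6 constructs the walk.

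## 4 Closures and Matchings with Few Marked Variables

Let $\Phi$ be $(r,\delta)$-sparse. We first show that a small set of variables can be enlarged so that the clauses outside it satisfy Hall's condition with room to spare.

**Lemma 4.1.** *Every $Y\subseteq[n]$ with $|Y|\le\delta r/2$ has a superset $\operatorname{cl}(Y)$ with the following properties.*

1. *$|\operatorname{cl}(Y)|\le|Y|/\delta$.*
2. *If $Y\subseteq Y'$ and $|Y'|\le\delta r/2$, then $\operatorname{cl}(Y)\subseteq\operatorname{cl}(Y')$.*
3. *If $W=\operatorname{cl}(Y)\subseteq V$ and $|V|\le r$, then every $X\subseteq E(V)\setminus E(W)$ satisfies $|X|\le(1-\delta)\,|\operatorname{var}(X)\setminus W|$.*

*Proof.* Let $f(U)=(1-\delta)|U|-|E(U)|$. Since $E(U)\cap E(U')=E(U\cap U')$ and $E(U)\cup E(U')\subseteq E(U\cup U')$, we have
$$f(U\cup U')+f(U\cap U')\le f(U)+f(U').$$
Sparsity gives $f(U)\ge\delta|U|$ whenever $|U|\le r$.

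Call $U$ *optimal for $Y$* if it minimizes $f$ among the supersets of $Y$ of size at most $r$. Such a set satisfies $\delta|U|\le f(U)\le f(Y)\le|Y|$, and hence $|U|\le|Y|/\delta\le r/2$.

Suppose that $U$ is optimal for $Y$ and $U'$ is optimal for $Y'\supseteq Y$. Then $U\cap U'$ contains $Y$, so $f(U\cap U')\ge f(U)$ and therefore $f(U\cup U')\le f(U')$. As $|U\cup U'|\le r$, the union is optimal for $Y'$. Taking $Y'=Y$ shows that there is a largest optimal set, which we define to be $\operatorname{cl}(Y)$. This gives the first statement, and general $Y'$ gives the second.

For the third, let $U=W\cup\operatorname{var}(X)\subseteq V$. Optimality of $W$ gives $f(U)\ge f(W)$, so
$$(1-\delta)\,|U\setminus W|\ge|E(U)|-|E(W)|\ge|X|.\qquad\square$$

The spare room lets a matching avoid almost all variables of a sparse random set. If each of $N$ variables is marked with probability $q$, then about $qN$ are marked, but the matching needs only about $q^2N/\delta$ of them.

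**Lemma 4.2.** *Consider a bipartite graph between a set $\mathcal E$ of clauses and at most $N$ variables, with $|X|\le(1-\delta)|\Gamma(X)|$ for all $X\subseteq\mathcal E$. Mark each variable independently with probability $q\le1/4$. Let $b$ be a positive integer with*
$$qN\ge3b\qquad\text{and}\qquad q^2N\le\delta b/50.$$
*With probability at least $1-2^{1-b}$, some matching of $\mathcal E$ uses at most $b$ marked variables.*

*Proof.* Add isolated variables so that there are exactly $N$. Call a set $Y$ of variables *avoidable* if some matching of $\mathcal E$ uses none of them. The empty set is avoidable by Hall's theorem. An avoidable set $Y$ *blocks* $v\notin Y$ if $Y\cup\{v\}$ is not avoidable.

We claim that $Y$ blocks at most $|Y|/\delta$ variables. The function $X\mapsto|\Gamma(X)\setminus Y|-|X|$ is submodular, and it is nonnegative because $Y$ is avoidable. Its zeros are therefore closed under union. Let $X_0$ be the largest zero. If $Y$ blocks $v$, then Hall's theorem gives a zero $X$ with $v\in\Gamma(X)$. So all blocked variables lie in $\Gamma(X_0)\setminus Y$, which has $|X_0|$ elements. Moreover,
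$$|X_0|\le(1-\delta)|\Gamma(X_0)|\le(1-\delta)(|X_0|+|Y|).$$
Hence $|X_0|\le|Y|/\delta$, as claimed.

The number $h$ of marked variables exceeds $2qN$ with probability at most $e^{-qN/3}\le2^{-b}$. Condition on a value $h\le2qN$, and reveal the marked variables in uniformly random order. Start with $Y=\emptyset$. Add each revealed variable to $Y$ unless $Y$ blocks it, in which case we call it an *exception*. The final set $Y$ is avoidable, so some matching uses no marked variables other than exceptions.

Given the earlier variables, each revealed variable is uniform among at least $N-h\ge N/2$ candidates. At most $h/\delta$ of these are blocked, so it is an exception with probability at most $4q/\delta$. The probability of at least $b$ exceptions is thus at most
$$\binom hb\left(\frac{4q}{\delta}\right)^b\le\left(\frac{8e\,q^2N}{\delta b}\right)^b\le2^{-b}.\qquad\square$$

The next lemma lets us reduce the number of marked variables in a matching without using new ones.

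**Lemma 4.3.** *Let $\mu_1$ and $\mu_2$ be matchings of $\mathcal E$ in the same bipartite graph, and let $\Pi$ be a set of variables. There is a matching $\mu$ of $\mathcal E$ with*
$$\Pi\cap\operatorname{im}\mu\subseteq\operatorname{im}\mu_1\qquad\text{and}\qquad|\Pi\cap\operatorname{im}\mu|\le|\Pi\cap\operatorname{im}\mu_2|.$$

*Proof.* The sets of variables that can be matched to distinct clauses are the independent sets of a matroid [18]. Its bases are the images of the matchings of $\mathcal E$. Extend the independent set $\operatorname{im}\mu_2\setminus\Pi$ to a basis by adding elements of the basis $\operatorname{im}\mu_1$. Exactly $|\Pi\cap\operatorname{im}\mu_2|$ elements are added, and every element of $\Pi$ in the resulting basis is one of them. $\square$

## 5 Quotas and a Bound on the Number of Guarded Clauses

The adversary can guard only a few clauses at a time. With equal quotas, a single set $B$ could come close to the quotas of very many clauses. We prevent this by lowering each quota by a random amount with a memoryless distribution. A set that comes close to many quotas is then very likely to exceed one of them.

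There are too many sets $B$ for a direct union bound. However, the relevant intersection sizes are approximately determined by a small sample of $B$, and there are few samples. As a result, the bound in the following lemma does not depend on $b$. This is what will allow us to choose all parameters consistently.

**Lemma 5.1.** *Let $\ell\ge2$, $b\ge1$ and $K\ge1$ be integers, and let $\lambda=\lceil\log_2(n+1)\rceil$. Let $(S_A)_{A\in\mathcal A}$ be a family of at most $2^\ell$ subsets of $[n]$. There are quotas $t_A\in[b,2\ell b]$ with the following property. If $B\subseteq[n]$ satisfies $|B|\le Kb$ and*
$$|B\cap S_A|\le t_A\quad\text{for all }A\in\mathcal A,$$
*then at most $M=32K^2\ell\lambda$ indices $A$ satisfy $|B\cap S_A|>t_A-2b$.*

*Proof.* Let $s=K^2\ell$. A *sketch* consists of a number $h\in\{0,\dots,n\}$ and a tuple $(v_1,\dots,v_s)\in[n]^s$. It defines the estimates
$$a_A=\frac hs\cdot|\{i:v_i\in S_A\}|.$$
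There are at most $2^{\lambda(s+1)}\le2^{2\lambda s}$ sketches.

Every $B$ with $|B|\le Kb$ has a sketch with
$$\big|a_A-|B\cap S_A|\big|\le b\quad\text{for all }A\in\mathcal A.\tag{5.1}$$
For $B=\emptyset$ take $h=0$. Otherwise take $h=|B|$ and draw the $v_i$ independently and uniformly from $B$. By Hoeffding's bound, (5.1) fails for a given $A$ with probability at most $2e^{-2s/K^2}=2e^{-2\ell}$. Since $2^\ell\cdot2e^{-2\ell}<1$, a suitable sketch exists.

Now choose independent nonnegative integers $G_A$ with $\Pr[G_A\ge j]=2^{-j}$, and set
$$t_A=b\cdot(2\ell-G_A).$$
All quotas lie in $[b,2\ell b]$, except with probability at most $2^\ell\cdot2^{-2\ell}\le1/4$.

Fix a sketch. Call $A$ *close* if $t_A<a_A+3b$, and *exceeded* if $t_A<a_A-b$. Call the sketch *bad* if more than $M$ indices are close and none is exceeded. Let $j_A$ be the least nonnegative integer with $b(2\ell-j_A)<a_A+3b$. Then $A$ is close exactly if $G_A\ge j_A$, and it is exceeded if $G_A\ge j_A+4$. Given the set of close indices, the events $G_A\ge j_A+4$ for these indices are independent and have probability $1/16$ each. Hence the sketch is bad with probability at most
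$$(15/16)^M\le e^{-M/16}=e^{-2\lambda s}.$$
Some sketch is therefore bad with probability at most $(2/e)^{2\lambda s}\le(2/e)^4<1/2$. We can thus fix quotas in $[b,2\ell b]$ for which no sketch is bad.

Let $B$ be as in the statement, and take a sketch that satisfies (5.1). No index is exceeded, because $t_A\ge|B\cap S_A|\ge a_A-b$. So at most $M$ indices are close. Every $A$ with $|B\cap S_A|>t_A-2b$ has $t_A<a_A+3b$ and is therefore close. $\square$

## 6 The Adversary and a Lower Bound on the Size of Refutations

We now prove Theorem 1.2. Let $\Phi$, $r$, $\delta$, $\lambda$ and $\ell$ be as in that theorem, and suppose that $\mathcal R$ is a refutation of $\Phi$ of size at most $2^\ell$. Set
$$K=\frac{33\ell}{\delta},\qquad M=32K^2\ell\lambda,\qquad b=4\ell M,\qquad q=\frac{\delta^2}{1200\,\ell M},\qquad w=\frac{8\ell b}{q},\qquad N=\frac{3Mw}{\delta}.$$
All of these except $q$ are integers. Substitution gives
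$$qN=\frac{24\ell Mb}{\delta}\ge3b,\qquad q^2N=\frac{\delta b}{50},\qquad 2N=230400\cdot34848^3\cdot\frac{\lambda^3\ell^{12}}{\delta^9}\le r.\tag{6.1}$$

### 6.1 Marking the variables

Call a clause of $\mathcal R$ *narrow* if it has fewer than $w$ literals. Let $\mathcal A$ be the set of clauses of $\mathcal R$ with exactly $w$ literals. A *guard set* is a subset of $\mathcal A$ with at most $M$ elements. The empty clause is not in $\mathcal A$, so there are at most $(|\mathcal A|+1)^M\le2^{\ell M}$ guard sets.

For a narrow clause $C$ and guard sets $\mathcal G,\mathcal G'$, define the regions
$$\begin{aligned}V(C,\mathcal G)&=\operatorname{cl}\big(\operatorname{var}(C)\cup\operatorname{var}(\mathcal G)\big),\\ V^+(C,\mathcal G,\mathcal G')&=\operatorname{cl}\big(\operatorname{var}(C)\cup\{x_C\}\cup\operatorname{var}(\mathcal G)\cup\operatorname{var}(\mathcal G')\big).\end{aligned}$$
The second is defined only for $C\notin\Phi$. Each generating set has at most $3Mw=\delta N\le\delta r/2$ elements. By Lemma 4.1, these regions exist and have at most $N$ elements.

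The *relevant pairs* are the pairs of nested regions of the forms
$$\big(V(C,\emptyset),\,V(C,\mathcal G)\big)\qquad\text{and}\qquad\big(V(C,\mathcal G),\,V^+(C,\mathcal G,\mathcal G')\big).$$
There are at most $2\cdot2^\ell\cdot2^{2\ell M}\le2^{3\ell M}$ of them. They depend only on $\Phi$ and $\mathcal R$, and not on the random choices made next.

Given a set $\Pi\subseteq[n]$ of *marked* variables and an assignment $\sigma$, let $C^*$ be the set of marked variables of $C$ whose literal in $C$ is true under $\sigma$. An assignment that falsifies $C$ differs from $\sigma$ on all of $C^*$.

**Lemma 6.1.** *There are $\Pi$ and $\sigma$ with the following properties.*

1. *$|A^*|>2\ell b$ for every $A\in\mathcal A$.*
2. *$|\Pi\cap V(C,\emptyset)|\le16\ell b/\delta$ for every narrow clause $C$.*
3. *For every relevant pair $(W,V)$, the clauses of $E(V)\setminus E(W)$ can be matched to variables of their own in $V\setminus W$, using at most $b$ marked variables.*

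*Proof.* Mark each variable independently with probability $q$, and independently choose $\sigma$ uniformly at random.

For $A\in\mathcal A$, the size of $A^*$ is binomial with mean $qw/2=4\ell b$. So the first property fails with probability at most $2^\ell e^{-\ell b/2}$.

For narrow $C$ we have $|V(C,\emptyset)|\le w/\delta$. Its number of marked variables is dominated by a binomial with mean $8\ell b/\delta$. So the second property fails with probability at most $2^\ell e^{-8\ell b/(3\delta)}$.

For a relevant pair $(W,V)$, join each clause of $E(V)\setminus E(W)$ to its variables in $V\setminus W$. By Lemma 4.1 and (6.1), this graph satisfies the assumptions of Lemma 4.2. So the third property fails with probability at most $2^{3\ell M}\cdot2^{1-b}=2^{1-\ell M}$.

The three failure probabilities sum to less than one. $\square$

Fix such $\Pi$ and $\sigma$. Then fix quotas $t_A\in[b,2\ell b]$ by applying Lemma 5.1 to the sets $S_A=A^*$ for $A\in\mathcal A$.

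### 6.2 Walking through the refutation

From now on, every matching sends each clause to one of its own variables. A matching $\mu$ *fits* a clause $C$ if, whenever $\mu(D)\in\operatorname{var}(C)$, this variable has opposite signs in $D$ and in $C$.

**Definition 6.2.** A *position* is a triple $(C,\mathcal G,\mu)$, where $C$ is a narrow clause, $\mathcal G$ is a guard set, and $\mu$ is a matching of $E(V(C,\mathcal G))$ that fits $C$. Let
$$B=C^*\cup(\Pi\cap\operatorname{im}\mu).$$
The position is *safe* if $|B|\le Kb$ and
$$|B\cap A^*|\le\begin{cases}t_A&\text{for }A\in\mathcal G,\\ t_A-b&\text{for }A\in\mathcal A\setminus\mathcal G.\end{cases}$$

Thus a clause of $\mathcal A$ is either guarded or can absorb $b$ further departures. We show that the adversary can preserve this.

**Lemma 6.3.** *If $(C,\mathcal G,\mu)$ is a safe position, then $C\notin\Phi$, and there is a safe position $(C',\mathcal G',\mu')$ in which $C'$ is a premise of $C$.*

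*Proof.* Write $V=V(C,\mathcal G)$. If $C$ belonged to $\Phi$, then it would lie in $E(V)$, and $\mu(C)$ would have opposite signs in $C$ and in $C$. Hence $C\notin\Phi$. Let $x=x_C$.

*Step 1: Choosing the new guards.* Let
$$\mathcal G'=\{A\in\mathcal A:|B\cap A^*|>t_A-2b\}.$$
The set $B$ has at most $Kb$ elements and respects all quotas. By Lemma 5.1, $\mathcal G'$ is a guard set.

*Step 2: Extending the matching.* Let $V^+=V^+(C,\mathcal G,\mathcal G')$. The pair $(V,V^+)$ is relevant and $\operatorname{im}\mu\subseteq V$. By Lemma 6.1 we can extend $\mu$ to a matching $\mu_1$ of $E(V^+)$ whose additional variables lie outside $V$ and include at most $b$ marked ones. Since $\operatorname{var}(C)\subseteq V$, the matching $\mu_1$ fits $C$.

Let $B_1=C^*\cup(\Pi\cap\operatorname{im}\mu_1)$. Then $B_1\setminus B$ has at most $b$ elements and is disjoint from $V$. For $A\in\mathcal G$ we have $A^*\subseteq V$, so $B_1\cap A^*=B\cap A^*$. For $A\notin\mathcal G$ we have $|B\cap A^*|\le t_A-b$, and for $A\notin\mathcal G'$ we have $|B\cap A^*|\le t_A-2b$. Consequently,
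$$|B_1\cap A^*|\le t_A\ \text{ for all }A\in\mathcal A,\qquad|B_1\cap A^*|\le t_A-b\ \text{ for all }A\in\mathcal A\setminus\mathcal G'.\tag{6.2}$$

*Step 3: Choosing the premise.* If $x=\mu_1(D)$ for some clause $D$, let $C'$ be the premise in which $x$ has the sign opposite to its sign in $D$. Otherwise, let $C'$ be the premise whose literal on $x$ is false under $\sigma$.

All other literals of $C'$ belong to $C$, so $\mu_1$ fits $C'$. Furthermore, $x$ can belong to $(C')^*$ only if it is marked and used by $\mu_1$. Hence
$$(C')^*\subseteq B_1.\tag{6.3}$$
The clause $C'$ has at most $w$ literals. If it had exactly $w$, then $C'\in\mathcal A$, and (6.3) and Lemma 6.1 would give
$$|B_1\cap(C')^*|=|(C')^*|>2\ell b\ge t_{C'}.$$
This contradicts (6.2), so $C'$ is narrow.

*Step 4: Rearranging the matching.* Let $W'=V(C',\emptyset)$ and $V'=V(C',\mathcal G')$. By Lemma 4.1, $W'\subseteq V'\subseteq V^+$. Consider the graph that joins each $D\in E(V')$ to all its variables, except those that occur in $C'$ with the same sign as in $D$. The matchings of $E(V')$ in this graph are exactly those that fit $C'$. The restriction of $\mu_1$ is one of them.

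We construct a second one, $\mu_2$. On $E(W')$ it agrees with $\mu_1$, and so it uses only variables of $W'$ there. On $E(V')\setminus E(W')$ it is the matching that Lemma 6.1 provides for the relevant pair $(W',V')$. This part uses only variables outside $W'\supseteq\operatorname{var}(C')$. Hence $\mu_2$ is injective and fits $C'$. It uses at most $16\ell b/\delta+b$ marked variables.

Lemma 4.3 now gives a matching $\mu'$ of $E(V')$ that fits $C'$ and uses at most $16\ell b/\delta+b$ marked variables, all of which are used by $\mu_1$. Let $B'=(C')^*\cup(\Pi\cap\operatorname{im}\mu')$. Since $(C')^*\subseteq\Pi\cap W'$,
$$|B'|\le\frac{16\ell b}{\delta}+\frac{16\ell b}{\delta}+b\le Kb.$$
By (6.3) we also have $B'\subseteq B_1$. Thus (6.2) shows that $(C',\mathcal G',\mu')$ is safe. $\square$

*Proof of Theorem 1.2.* We have $\operatorname{cl}(\emptyset)=\emptyset$ by Lemma 4.1 and $E(\emptyset)=\emptyset$ by sparsity. The empty clause, the empty guard set and the empty matching therefore form a position with $B=\emptyset$. It is safe because all quotas are at least $b$. Repeated application of Lemma 6.3 gives an infinite sequence of clauses of $\mathcal R$, each earlier than the one before. This is a contradiction. $\square$

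## 7 A Simple Upper Bound on the Size of Refutations

For the upper bound we branch on the $k-2$ most probable variables. Every branch then contains a non-uniform random 2-SAT formula.

**Lemma 7.1.** *If $p_1\in o(1)$ and $m\cdot p_1\cdots p_{k-2}\cdot\sum_{i\ge k}p_i^2\in\omega(1)$, then non-uniform random $k$-SAT a.a.s. has a refutation of size $O(n)$.*

*Proof.* Fix one of the $2^{k-2}$ clauses $H$ with $\operatorname{var}(H)=[k-2]$. Since $p_1\in o(1)$, a random clause contains $H$ with probability $\Omega(p_1\cdots p_{k-2})$. By the Chernoff bound, a.a.s. at least $m'$ of the sampled clauses contain $H$, for some $m'\in\omega(1/\sum_{i\ge k}p_i^2)$.

Condition on which clauses contain $H$. After deleting $H$, they are independent non-uniform random 2-clauses on the remaining variables, with probabilities
$$p_i'=\frac{p_{i+k-2}}{1-p_1-\dots-p_{k-2}}.$$
As $\sum_{i\ge2}(p_i')^2\ge\sum_{i\ge k}p_i^2$, these 2-clauses are a.a.s. unsatisfiable by Theorem 2.2.

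An unsatisfiable 2-CNF formula contains implication paths from some literal to its negation and back, each with at most $2n$ edges. Resolving along them gives a refutation of size $O(n)$. The same steps applied to the original clauses derive $H$. Finally, the $2^{k-2}$ clauses $H$ have a refutation of constant size. $\square$

## 8 Putting it All Together

It remains to show that random formulas are sparse. We take $\delta$ of order $1/\log n$, which makes the radius $r$ proportional to $T$.

**Lemma 8.1.** *Let $k\ge3$, $n\ge8$, $\lambda=\lceil\log_2(n+1)\rceil$ and $a=32e\cdot2^kk^{k-1}$. With probability $1-O(T^{-2})$, non-uniform random $k$-SAT is $(r,\delta)$-sparse for $r=T/(2a)$ and $\delta=1/\lambda$.*

*Proof.* We may assume that $T$ is larger than a constant depending on $k$. Since $p_1^{k-1}\le T^{-(k-2)}$, the probability that $k$ independent variables are distinct is then at least $1-\binom k2p_1\ge1/2$.

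Suppose that a set of $u\le r$ variables violates sparsity. It contains $t=\lfloor(1-2\delta)u\rfloor+1\le u$ of the sampled clauses. As $\delta\le1/4$, we have
$$u<\frac{t}{1-2\delta}\le(1+4\delta)t\le 2t.$$
Since $u\ge k\ge3$, this implies $t\ge2$.

Fix $t$ clause indices, and draw their $kt$ variables independently, at first without conditioning on distinctness. If at most $(1+4\delta)t$ different variables appear, then at least $(k-1-4\delta)t$ draws repeat an earlier variable. Given the earlier draws, each draw does so with probability at most $ktp_1$. Conditioning on distinctness within the clauses increases probabilities by a factor of at most $2^t$. The probability that some $t$ clauses cover at most $(1+4\delta)t$ variables is therefore at most
$$\binom mt\cdot2^t\cdot2^{kt}\cdot(ktp_1)^{(k-1-4\delta)t}.$$
This bound is trivially valid if $ktp_1>1$.

From $p_1\ge1/n$ we get $(ktp_1)^{-4\delta}\le n^{4/\lambda}\le16$. Together with $\binom mt\le(em/t)^t$, this bounds the expression by
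$$\left(a\cdot m\,p_1^{k-1}\,t^{k-2}\right)^t=\left(a\cdot(t/T)^{k-2}\right)^t\le\left(\frac{at}{T}\right)^t\le\left(\frac{at}{T}\right)^2\cdot2^{2-t}$$
for $2\le t\le r$. The sum over $t$ is $O(T^{-2})$. $\square$

*Proof of Theorem 1.1.* The second statement is Lemma 7.1. For the first, take $r$ and $\delta=1/\lambda$ from Lemma 8.1, and let
$$\ell=\left\lfloor\frac{(r/10^{19})^{1/12}}{\lambda}\right\rfloor.$$

*Case 1: $\ell\ge2$.* Then $T\ge\lambda^{12}$, so $\Phi$ is $(r,\delta)$-sparse with probability $1-O(\lambda^{-24})$. Moreover,
$$r\ge10^{19}(\lambda\ell)^{12}=10^{19}\lambda^3\ell^{12}\delta^{-9}.$$
By Theorem 1.2, every refutation has size greater than $2^\ell$, and $\ell\in\Omega(T^{1/12}/\ln n)$.

*Case 2: $\ell<2$.* Then $T^{1/12}/\ln n$ is bounded by a constant depending only on $k$. For sufficiently small $c$ the claimed bound is at most $2$, and every refutation of $\Phi$ has at least that size. $\square$

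## 9 Example Applications of our Theorem

We apply Theorem 1.1 to the three ensembles considered in [21]. Its first statement gives a superpolynomial bound whenever $T\in\omega(\ln^{24}n)$.

### 9.1 Random k-SAT

**Corollary 9.1.** *For uniform random $k$-SAT with $k\ge3$, the following hold a.a.s.*

1. *If $m\le n^{k-1-\varepsilon}$ for a constant $\varepsilon>0$, then every refutation has size $\exp(\Omega(n^{\varepsilon/(12(k-2))}/\ln n))$.*
2. *If $m\in o(n^{k-1}/\ln^{24(k-2)}n)$, then every refutation has size $n^{\omega(1)}$.*

*Proof.* Here $p_1=1/n$, so $T=(n^{k-1}/m)^{1/(k-2)}$. $\square$

By [6], polynomial-size refutations exist for $m\ge n^{k-1}/\ln^{k-2}n$. The second statement is thus optimal up to the exponent of the logarithm.

### 9.2 Power-law Random k-SAT

In this model $p_i$ is proportional to $i^{-1/(\beta-1)}$ for a constant $\beta>2$. Let $\gamma=(\beta-2)/(\beta-1)$.

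**Corollary 9.2.** *For power-law random $k$-SAT with $k\ge3$, the following hold a.a.s.*

1. *If $m\le n^{(k-1)\gamma-\varepsilon}$ for a constant $\varepsilon>0$, then every refutation has size $\exp(n^{\Omega(1)})$.*
2. *If $m\in\omega(n^{(k-2)\gamma+\min\{1,2\gamma\}})$, then there is a refutation of size $O(n)$.*

*Proof.* The normalizing sum is $\Theta(n^\gamma)$, so $p_1,\dots,p_k\in\Theta(n^{-\gamma})$. In the first case this gives $T\in\Omega(n^{\varepsilon/(k-2)})$. For the second, $\sum_{i\ge k}p_i^2$ is at least $p_k^2\in\Omega(n^{-2\gamma})$, and it is $\Omega(1/n)$ by the Cauchy–Schwarz inequality. $\square$

For $\beta>(2k-3)/(k-2)$, the first statement covers all constant densities. This includes the satisfiability threshold, which lies at linear $m$ for $\beta>(2k-1)/(k-1)$ [20].

### 9.3 Geometric Random k-SAT

In this model $p_i$ is proportional to $g^{-(i-1)/n}$ for a constant $g>1$.

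**Corollary 9.3.** *Both statements of Corollary 9.1 hold for geometric random $k$-SAT. If $m\in\omega(n^{k-1})$, then a.a.s. there is a refutation of size $O(n)$.*

*Proof.* All $p_i$ lie between $1/(gn)$ and $g/n$. Hence $T\in\Theta((n^{k-1}/m)^{1/(k-2)})$ and $p_1\cdots p_{k-2}\sum_{i\ge k}p_i^2\in\Theta(n^{-(k-1)})$. $\square$

## 10 Discussion and Future Work

Random $k$-SAT stays hard for resolution until it has $n^{k-1}$ clauses, up to a polylogarithmic factor. At that point a few branching steps expose an unsatisfiable 2-SAT formula. Local sparsity alone rules out short refutations at substantially lower densities, including the range in which spectral algorithms already succeed.

Two gaps remain. In the uniform model, for $T\ge\ln n$, the logarithm of the minimum refutation size lies between $\Omega(T^{1/12}/\ln n)$ and $O(T)$, and we expect the upper bound to be closer to the truth. For power laws, the two exponents in Corollary 9.2 differ. There a few frequent variables can force many rare ones, which violates sparsity without necessarily helping a refutation. A weighted form of Theorem 1.2 might show that the reduction to 2-SAT is essentially optimal in that case too.

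It would also be interesting to know whether quotas can replace random restrictions in stronger proof systems, such as resolution over DNFs of bounded width.
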